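\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\Rips}{\mathcal{R}}

\begin{document}

\title{Finiteness properties of Bieri--Strebel groups on the interval}
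\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65; Secondary 20J05, 57M07, 37E05}
\keywords{Bieri--Strebel group, Stein group, Thompson's group, finiteness properties, quasi-retract, valuation}

\begin{abstract}
For a finitely generated group $P$ of positive rationals, let $F_P$ be the group of piecewise linear homeomorphisms of $[0,1]$ with slopes in $P$ and breakpoints in $\Z[P]$. We show that $F_P$ is always finitely generated, and that it is of type $\F_\infty$ only in the case treated by Stein, where $P$ is generated by integers. For cyclic $P$, this is also the only case in which $F_P$ is finitely presented. We also determine all real $\lambda$ for which $F_{\langle\lambda\rangle}$ is finitely generated. It turns out that the necessary conditions of Bieri and Strebel are not sufficient.
\end{abstract}

\maketitle

\section*{Introduction}

Let $P$ be a non-trivial multiplicative group of positive real numbers. The \emph{Bieri--Strebel group} $F_P$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with slopes in $P$ and with finitely many breakpoints, all in the ring $\Z[P]$. We write $F_\lambda$ if $P=\langle\lambda\rangle$, so $F_2$ is Thompson's group $F$. Deciding which of these groups are finitely generated or finitely presented is a problem that goes back to the 1985 notes of Bieri and Strebel, published as \cite{BS16}. We prove:

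\begin{mainthm}
Let $P\le\Q_{>0}$ be finitely generated of rank $r\ge1$. Then $F_P$ is finitely generated. It is of type $\F_\infty$ if $P$ is generated by integers, and otherwise it is not of type $\FP_{r+1}$.
\end{mainthm}

The assertion about groups generated by integers is Stein's theorem \cite{Ste92}, and the other two assertions are proved here. Theorem~\ref{thm:precise} is a more precise version that allows algebraic slopes. In rank one the Main Theorem determines all finiteness properties:

\begin{introcor}
For rational $\lambda>1$ the group $F_\lambda$ is finitely generated, and it is finitely presented if and only if $\lambda$ is an integer.
\end{introcor}

We also settle finite generation for every real $\lambda>1$ (Corollary~\ref{cor:cyclic}). The group $F_\lambda$ is finitely generated if and only if $\lambda$ is algebraic and is either a unit or not Galois conjugate to $\lambda^{-1}$.

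Bieri and Strebel showed that finite generation forces $P$ to be finitely generated and the ideal generated by the elements $p-1$, $p\in P$, to have finite index in $\Z[P]$. They asked whether conditions of this kind suffice, and Example~\ref{ex:notfg} shows that they do not. Finite presentations have been obtained from regular subdivisions of the interval. This was done for integer slopes by Bieri and Strebel \cite{BS16}, Brown \cite{Bro87} and Stein \cite{Ste92}, and for certain irrational slopes by Cleary \cite{Cle00} and Winstone \cite{Win22}. The standard test case outside this framework is $F_{3/2}$, which Burillo and Felipe proved to be finitely generated \cite{BF24}. As far as we know, no finitely generated $F_P$ had been shown to have no finite presentation. For the discontinuous analogues of these groups, Tanner \cite{Tan23} studied finite generation using Nekrashevych's theory of expansive groupoids \cite{Nek19}.

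On the whole real line, the corresponding group retracts onto the affine group $\Z[P]\rtimes P$, so it inherits the obstructions known for metabelian groups. On a compact interval this homomorphism is lost. Our replacement is the idea of Skipper, Witzel and Zaremsky \cite{SWZ19}. They record the state of an element of a R\"over--Nekrashevych group at one marked point. The resulting map is not a homomorphism, but it is Lipschitz, and this is enough to import the failure of a finiteness property. The idea has since been used to construct further simple groups \cite{BZ22,LSW25}. Orbit graphs of a marked point also obstruct embeddings in Thompson's group $V$ \cite{HSZ26}.

We record the affine germ of an element of $F_P$ at a marked point. In \cite{SWZ19} the target of the Lipschitz map is a subgroup, so the map is a quasi-retraction and Alonso's theorem \cite{Alo94} applies. We have no such section. We show instead that cycles lift up to an obstruction in a finite-dimensional space, and this is enough when there are infinitely many independent cycles to choose from.

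Two questions remain open. For $r\ge2$ we only bound the finiteness length of $F_P$ from above, and for irrational slopes we prove no new cases of finite presentability.

Sections~\ref{sec:rips} and~\ref{sec:groups} contain background on finiteness properties and on the groups, and Section~\ref{sec:germs} introduces the germ map. Finite generation is decided in Section~\ref{sec:fg}. Independently of that, we lift cycles in Section~\ref{sec:lift} and disprove type $\FP_m$ in Section~\ref{sec:negative}. Section~\ref{sec:proof} contains the proof of the Main Theorem and examples.

\section{Finiteness properties and Rips complexes}\label{sec:rips}

A group $G$ is of type $\FP_m$ over a commutative ring $k$ if the trivial $kG$-module $k$ has a free resolution that is finitely generated in degrees at most $m$. If no ring is mentioned we mean $\Z$. Type $\FP_m$ implies type $\FP_m$ over every field, and finitely presented groups are of type $\FP_2$. Type $\F_\infty$ amounts to being finitely presented and of type $\FP_m$ for all $m$.

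\begin{definition}[Rips complex]
Let $X\subseteq G$ be a symmetric subset containing $1$. We write $\Rips_X(G)$ for the simplicial set of tuples $(g_0,\dots,g_j)$ such that $g_ig_{i'}^{-1}\in X$ for all $i,i'$.
\end{definition}

Sets used as subscripts of $\Rips$ are always assumed to be symmetric and to contain $1$. The group $G$ acts freely on $\Rips_X(G)$ from the right. If $X$ is finite then there are finitely many orbits in each dimension. For $L=1$, the next lemma is part of Brown's criterion \cite{Bro87}.

\begin{lemma}\label{lem:finite_image}
Let $k$ be a field, let $G$ be of type $\FP_{d+1}$ over $k$, and let $L\le G$ be such that $H_d(L;k)$ is finite-dimensional. Then every finite $X\subseteq G$ lies in a finite $X'\subseteq G$ such that
\[
H_d(\Rips_X(G)/L;k)\to H_d(\Rips_{X'}(G)/L;k)
\]
has finite-dimensional image.
\end{lemma}

\begin{proof}
Let $Q_*$ be a free resolution of $k$ that is finitely generated up to degree $d+1$. The complex $C_*(\Rips_G(G))$ is also a free resolution. Hence there are equivariant, augmentation preserving chain maps
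\[
C_*(\Rips_X(G))\to Q_*\to C_*(\Rips_G(G)),
\]
and their composite is equivariantly homotopic to the inclusion. By finite generation there is a finite $X'\supseteq X$ such that $C_*(\Rips_{X'}(G))$ contains the image of $Q_{\le d+1}$ and the image of $C_{\le d}(\Rips_X(G))$ under the homotopy. Taking $L$-coinvariants, we see that the map in the statement factors through $H_d(L;k)$.
\end{proof}

\section{Bieri--Strebel groups}\label{sec:groups}

Until Section~\ref{sec:proof}, $P$ is a non-trivial finitely generated group of positive real algebraic numbers, and $G=F_P$. We extend elements of $G$ by the identity to all of $\R$.

\subsection{Admissible maps}

Put $K=\Q(P)$ and $A=\Z[P]$, and let $A_0$ be the ideal of $A$ generated by all $p-1$ with $p\in P$. Let $\calS$ be the finite set of normalized discrete valuations of $K$ that are non-trivial on $P$. The integral closure of $A$ is the ring $\calO_\calS$ of $\calS$-integers, and it is a finite $A$-module. So $A_0$ contains a non-zero ideal of $\calO_\calS$ and has finite index in $\calO_\calS$. Since $A_0$ has arbitrarily small non-zero elements, it is dense in $\R$.

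The affine group we need is
\[
M=\{t\mapsto pt+b\mid p\in P,\ b\in A_0\}\cong A_0\rtimes P.
\]
Its orbits on $A$ are the finitely many cosets of $A_0$. The stabilizer $M_a\cong P$ of $a\in A$ consists of the dilations $\delta_{a,p}(t)=a+p(t-a)$.

\begin{definition}[Admissible]
A continuous map from an interval to $\R$ is \emph{admissible} if it has finitely many breakpoints, all in $A$, and its affine pieces belong to $M$. For an open interval $U$, let $B(U)$ be the group of admissible homeomorphisms of $\R$ whose support is contained in a compact subset of $U$. We put $B=B((0,1))$.
\end{definition}

A piecewise linear map with slopes in $P$ and finitely many breakpoints, all in $A$, is admissible as soon as one of its pieces lies in $M$, because consecutive pieces differ by some $\delta_{a,p}$. So $G$ is the group of admissible homeomorphisms supported in $[0,1]$. Taking the slopes at $0$ and $1$ gives a homomorphism $G\to P\times P$ with kernel $B$.

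\begin{theorem}[{\cite[Theorem~A4.1]{BS16}}]\label{thm:intervals}
Let $a<b$ and $a'<b'$ be elements of $A$ with $b-a\equiv b'-a'$ modulo $A_0$. Then there is an increasing piecewise linear homeomorphism $[a,b]\to[a',b']$ with slopes in $P$ and finitely many breakpoints, all in $A$.
\end{theorem}

This homeomorphism is admissible if also $a\equiv a'$ modulo $A_0$.

\begin{lemma}[Extension]\label{lem:extension}
Let $f$ be an admissible map on an interval $[a,b]$ with $a,b\in A$, and let $U$ be an open interval containing $[a,b]$ and its image. Then $f$ extends to an element of $B(U)$.
\end{lemma}

\begin{proof}
Choose $c,c'\in A\cap U$ such that both intervals lie in $(c,c')$. Theorem~\ref{thm:intervals} gives admissible homeomorphisms $[c,a]\to[c,f(a)]$ and $[b,c']\to[f(b),c']$.
\end{proof}

\subsection{Homology of the compactly supported subgroups}

In this subsection the coefficients are $\Z$ or a field. The first lemma is a standard argument for groups of compactly supported homeomorphisms.

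\begin{lemma}\label{lem:stable}
Let $U\subseteq U'$ be non-empty open intervals. The inclusion $B(U)\to B(U')$ induces an isomorphism in homology. An admissible homeomorphism of $\R$ that preserves $U$ acts trivially on $H_*(B(U))$.
\end{lemma}

\begin{proof}
For a compact interval $I$ with endpoints in $A$, let $G_I$ be the group of admissible homeomorphisms supported in $I$. Then $B(U)$ is the directed union of the $G_I$ with $I\subset U$. On such an $I$, an admissible homeomorphism preserving $U$ agrees with an element of $B(U)$ by Lemma~\ref{lem:extension}. Inner automorphisms act trivially on homology, so the second claim follows.

If $I\subset U'$ then some element of $M$ takes $I$ into $U$. Hence $G_I$ is conjugate in $B(U')$ to a subgroup of $B(U)$, which proves surjectivity. For injectivity, suppose that $I\subset U$ and that a class in $H_*(G_I)$ dies in $G_{I'}$, where $I'\subset U'$ contains $I$ in its interior. By Theorem~\ref{thm:intervals} and the density of $A_0$, there is an admissible map $I'\to U$ that is the identity on $I$. Conjugating by it shows that the class dies in $B(U)$.
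\end{proof}

\begin{lemma}\label{lem:fg_homology}
If $H_q(G)$ is finitely generated for all $q\le m$, then so is $H_q(B)$.
\end{lemma}

\begin{proof}
Consider the spectral sequence $E^2_{p,q}=H_p(G/B;H_q(B))\Rightarrow H_{p+q}(G)$. The group $G/B$ is finitely generated abelian and acts trivially, so $E^2_{0,q}=H_q(B)$. By induction on $q$, all terms in the rows below row $q$ are finitely generated. So the surjection $E^2_{0,q}\to E^\infty_{0,q}\subseteq H_q(G)$ has finitely generated kernel and image.
\end{proof}

\section{Germs at a marked point}\label{sec:germs}

Fix $x\in(0,1)\setminus A$. Every $g\in G$ agrees near $x$ with a unique element $g_x\in M$. Let $L_x\le G$ be the subgroup of elements that are the identity near $x$. Then $g_x=h_x$ if and only if $gL_x=hL_x$. By Lemma~\ref{lem:extension}, every $y\in M$ with $y(x)\in(0,1)$ is of the form $g_x$.

The chain rule reads
\[
(sg)_x=s_{g(x)}\,g_x ,
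\]
and a given $s$ has only finitely many affine pieces. This is the mechanism behind the quasi-retraction in \cite[Section~5]{SWZ19}, and it gives:

\begin{observation}\label{obs:germ}
Let $X\subseteq G$ be finite, and let $\Sigma\subseteq M$ contain all affine pieces of elements of $X$. Then $g\mapsto g_x$ induces a simplicial map $\rho\colon\Rips_X(G)/L_x\to\Rips_\Sigma(M)$.
\end{observation}

To move around in the image of $\rho$, we must keep the marked point inside the interval. Fix a compact interval $J\subset(0,1)$ with endpoints in $A$ and with non-empty interior $O$.

Let $\Ad$ be the product of the completions of $K$ at the places in $\calS$ and at all archimedean places other than the inclusion $K\subset\R$. If $K=\Q$ then $\Ad=\prod_{p\in\calS}\Q_p$. The ring $\calO_\calS$ is a cocompact lattice in $\R\times\Ad$, and hence so is $A_0$. We regard $M$ as a subgroup of the locally compact group
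\[
\widehat M=\{t\mapsto pt+\beta\mid p\in P,\ \beta\in\Ad\}\cong\Ad\rtimes P,
\]
in which $P$ carries the discrete topology.

\begin{lemma}[Staying in the window]\label{lem:window}\leavevmode
\begin{enumerate}
\item There is a compact set $\Omega\subseteq\widehat M$ containing $1$ such that for all $t\in\R$ and $\gamma\in\widehat M$, some $y\in M\cap\Omega\gamma$ satisfies $y(t)\in O$.
\item A compact subset of $\widehat M$ contains only finitely many $\mu\in M$ with $\mu(O)\cap O\neq\emptyset$.
\item There is a finite set $\Sigma_1\subseteq M$ with the following property. If $t\in O$ and $\mu\in M$ satisfy $\mu(t)\in O$, then $\mu=\mu_n\cdots\mu_1$ with $\mu_i\in\Sigma_1$ and $\mu_i\cdots\mu_1(t)\in O$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is a compact set $D\times\Omega_0$ whose $A_0$-translates cover $\R\times\Ad$. Multiplying it by a small element of $P$ and then translating it by an element of $A_0$, we can assume that $D\subset O$. Let $\gamma$ have slope $p$ and translation part $\beta$. Choose $c\in A_0$ with $(pt,-\beta)+c\in D\times\Omega_0$, and let $y$ have slope $p$ and translation part $c$. Then $y(t)\in O$, and $y\gamma^{-1}$ is the translation by $c-\beta\in\Omega_0$.

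(2) Only finitely many slopes occur. The translation parts are bounded in both $\R$ and $\Ad$, and $A_0$ is discrete in $\R\times\Ad$.

(3) The archimedean factors of $\Ad$ are connected. For $v\in\calS$, the factor $K_v$ is the union of the $P$-conjugates of its valuation ring. So $\widehat M$ has a compact symmetric generating set $\Xi$ containing $1$. Choose $1=\gamma_0,\dots,\gamma_n=\mu$ with $\gamma_i\gamma_{i-1}^{-1}\in\Xi$. Put $y_0=1$ and $y_n=\mu$, and choose the other $y_i\in M\cap\Omega\gamma_i$ as in (1). The elements $\mu_i=y_iy_{i-1}^{-1}$ lie in $\Omega\Xi\Omega^{-1}$ and take a point of $O$ into $O$. By (2) they belong to a finite set that does not depend on $t$ or $\mu$.
\end{proof}

\section{Deciding type $\F_1$}\label{sec:fg}

We treat the commutator subgroup $B'$ and the quotient $B/B'$ separately. The first step is an analogue of Golan Polak's criterion for a subgroup of $F$ to contain $F'$ \cite{Gol23}, and it also works by gluing local solutions.

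\begin{proposition}\label{prop:commutator}
The group $B'$ is contained in a finitely generated subgroup of $G$.
\end{proposition}

\begin{proof}
Fix $\lambda\in P$ with $\lambda>1$. Choose $\varepsilon>0$ and a compact interval $J^+\subset(0,1)$ with endpoints in $A$ that contains the $\varepsilon$-neighborhood of $J$. For $\mu\in M$ with $\mu(J)\cap J\ne\emptyset$, choose $\tilde\mu\in B$ that agrees with $\mu$ on $J^+\cap\mu^{-1}(J^+)$. Let $\Gamma\le G$ be generated by the following finitely many elements.
\begin{enumerate}
\item[(a)] An element $\tau$ that agrees with $\delta_{0,1/\lambda}$ to the left of $J$ and with $\delta_{1,1/\lambda}$ to the right of $J$. The intervals $\tau^n(O)$ exhaust $(0,1)$.
\item[(b)] The $\tilde\mu$ for those $\mu\in\Sigma_1$ with $\mu(O)\cap O\ne\emptyset$.
\item[(c)] For each $c$ in a set of representatives of $A/A_0$ chosen in $O$, and each $p$ in a basis of $P$, an element of $B$ that is the identity just to the left of $c$ and is $\delta_{c,p}$ just to the right of $c$.
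\item[(d)] The $\tilde\mu$ for finitely many $\mu$ of slope $\lambda$, chosen so that each point of $J$ is taken into $J$ by one of them.
\item[(e)] Finitely many elements of $B$, chosen so that each $t\in J$ is moved by one of them that lies in $B((t-\varepsilon,t+\varepsilon))$.
\end{enumerate}
These exist by Theorem~\ref{thm:intervals}, Lemma~\ref{lem:extension}, the density of $A_0$ and the compactness of $J$.

\emph{Step 1: if $U\subseteq(0,1)$ is an open interval, then $\Gamma\cap B(U)$ fixes no point $t\in U$.} Conjugating by a power of $\tau$, we can assume that $t\in J$. For large $n$ the ball of radius $\varepsilon\lambda^{-n}$ around $t$ lies in $U$. A product of $n$ generators from (d) takes this ball affinely onto the ball of radius $\varepsilon$ around a point of $J$. So a conjugate of a generator from (e) lies in $B(U)$ and moves $t$.

It follows that every orbit of $\Gamma\cap B(U)$ in $U$ accumulates at both ends of $U$.

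\emph{Step 2: for $f\in G$ and $t\in(0,1)$, some element of $\Gamma\cap B$ agrees with $f$ near $t$.} Conjugating by a power of $\tau$, we can assume that $t,f(t)\in O$. If $f$ is affine near $t$, use Lemma~\ref{lem:window}(3) and the generators from (b). Otherwise $t\in A$, and the germ of $f$ is the product of an affine germ and a germ that is the identity on the left and some $\delta_{t,p}$ on the right. A translation by an element of $A_0$ conjugates the latter germ to a product of germs of generators from (c) and their inverses. The germ of that translation is realized by the affine case.

\emph{Step 3: for $f\in B$ and $t<1$, some element of $\Gamma\cap B$ agrees with $f$ on $[0,t]$.} This holds for small $t>0$. Suppose that the supremum $t_*$ of the $t$ for which it holds is less than $1$. By Step~2 there are points $0<t_0<t_1<t_*<t_2<1$ and elements $h_1,h_2\in\Gamma\cap B$ such that $h_1=f$ on $[0,t_1]$ and $h_2=f$ on $[t_0,t_2]$.

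The element $g=h_2^{-1}h_1$ is the identity on $[t_0,t_1]$. So $g=g_-g_+$, where $g_-$ is supported in $[a,t_0]$ for some $0<a<t_0$ and $g_+$ is supported in $[t_1,1]$. By Step~1 there is $u\in\Gamma\cap B((0,t_1))$ with $u(a)>t_0$, and then there is $w\in\Gamma\cap B((t_0,1))$ with $wu(a)>t_2$. The element
\[
g'=w\,(g\,u\,g^{-1}u^{-1})\,w^{-1}=g_-\cdot(wu)\,g_-^{-1}\,(wu)^{-1}
\]
lies in $\Gamma\cap B$, and the last conjugate is supported to the right of $t_2$. Hence $h_2g'=f$ on $[0,t_2]$, which contradicts the definition of $t_*$.

\emph{Step 4: $B'\le\Gamma$.} Let $f,f'\in B$ be supported in $[a,b]\subset(0,1)$. Step~3 gives an element $fj\in\Gamma$ with $j$ supported in $[b,1]$. The mirror image of Step~3 gives an element $f'j'\in\Gamma$ with $j'$ supported in $[0,a]$. Thus $[f,f']=[fj,f'j']\in\Gamma$.
\end{proof}

The next result is in the spirit of the homology computations of Greenberg \cite{Gre87} and Ghys and Sergiescu \cite{GS87}. We give a direct proof.

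\begin{proposition}\label{prop:H1}
The group $H_1(B;\Z)$ is finitely generated if and only if $H_2(M;\Z)$ is.
\end{proposition}

\begin{proof}
Let $G_+$ be the group of admissible homeomorphisms of $\R$ that are the identity near $-\infty$. The germ at $+\infty$ gives a homomorphism $G_+\to M$ with kernel $B(\R)$, and it is surjective by Theorem~\ref{thm:intervals}. By Lemma~\ref{lem:stable}, the five-term sequence of this extension contains the exact sequence
\begin{equation}\label{eq:five}
H_2(G_+)\to H_2(M)\to H_1(B)\to H_1(G_+).
\end{equation}
Let $g_{a,p}\in G_+$ be the identity to the left of $a$ and $\delta_{a,p}$ to the right of $a$. These elements generate $G_+$, by induction on the number of breakpoints. The map $p\mapsto g_{a,p}$ is a homomorphism. If $a\equiv a'$ modulo $A_0$, then $g_{a,p}$ is conjugate to $g_{a',p}$ by an element of $G_+$ that is a translation on $[a,\infty)$. Hence $H_1(G_+)$ is finitely generated, and \eqref{eq:five} gives one implication.

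For the converse, let $C$ be the quotient of $H_2(M)$ by the images of the groups $H_2(M_a)$, $a\in A$. The $M_a$ fall into finitely many conjugacy classes, so the kernel of $H_2(M)\to C$ is finitely generated. By \eqref{eq:five} it suffices to show that the composite $H_2(G_+)\to H_2(M)\to C$ is zero.

By the universal coefficient theorem, there is a central extension $\widetilde M$ of $M$ by $C$ whose class evaluates on $H_2(M)$ as the quotient map. It splits over each $M_a$, since $M_a$ is free abelian and the class vanishes on $H_2(M_a)$. In particular the preimage of $M_a$ is abelian. We can therefore choose splittings $\delta_{a,p}\mapsto\hat\delta_{a,p}$ for representatives of the $M$-orbits on $A$ and transport them by conjugation, so that
\[
\hat\mu\,\hat\delta_{a,p}\,\hat\mu^{-1}=\hat\delta_{\mu(a),p}
\]
for every $a\in A$ and every lift $\hat\mu$ of any $\mu\in M$.

For $g\in G_+$ and $t\notin A$, define a lift $\hat g_t$ of the germ $g_t$ as follows. Start with $1$ near $-\infty$. Whenever the germ of $g$ is multiplied on the right by $\delta_{a,p}$ at a breakpoint $a$, multiply the lift on the right by $\hat\delta_{a,p}$. The identity $\widehat{(gh)}_t=\hat g_{h(t)}\hat h_t$ holds near $-\infty$. It is preserved as $t$ crosses a point $a\in A$, because
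\[
\hat\delta_{\mu(a),q}\,\hat\mu\,\hat\delta_{a,p}=\hat\mu\,\hat\delta_{a,qp}.
\]
Taking $t$ near $+\infty$, we obtain a homomorphism $G_+\to\widetilde M$ that lifts $G_+\to M$. So the class of the extension pulls back to zero on $G_+$, as required.
\end{proof}

\begin{theorem}\label{thm:fg}
The group $F_P$ is finitely generated if and only if $H_2(M;\Z)$ is.
\end{theorem}

\begin{proof}
If $G$ is finitely generated, then so is $H_1(B)$ by Lemma~\ref{lem:fg_homology}. Conversely, if $H_1(B)$ is finitely generated, then so is $G/B'$, and hence so is $G$ by Proposition~\ref{prop:commutator}. Now apply Proposition~\ref{prop:H1}.
\end{proof}

\section{Lifting cycles}\label{sec:lift}

In this section and the next, homology has coefficients in a fixed field $k$. The following proposition takes the place of the section of a quasi-retraction.

\begin{proposition}\label{prop:lift}
Let $d\ge1$, and suppose that $H_q(B)$ is finite-dimensional for $q<d$. Let $Z$ be a simplicial complex homeomorphic to a wedge of $d$-spheres. Suppose that each vertex $z$ is assigned an element $y_z\in M$ with $y_z(x)\in O$, and that there is a finite set $\Sigma_0\subseteq M$ containing $y_{z'}y_z^{-1}$ whenever $z$ and $z'$ are adjacent.

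Then there are a finite set $X\subseteq G$ and a subspace $W\le H_d(Z)$ of finite codimension with the following property. If $\Sigma$ contains $\Sigma_0$ and all affine pieces of elements of $X$, then the image of $W$ in $H_d(\Rips_\Sigma(M))$ under $z\mapsto y_z$ is contained in $\rho_*H_d(\Rips_X(G)/L_x)$.
\end{proposition}

\begin{proof}
We first describe the ways to lift a single simplex $\sigma$ of $Z$. For a vertex $z\in\sigma$ put
\[
J_{\sigma,z}=\bigcap_{z'\in\sigma}y_zy_{z'}^{-1}(J).
\]
This is a compact subinterval of $J$ with endpoints in $A$, and it contains $y_z(x)$ in its interior. The map $y_{z'}y_z^{-1}$ takes it onto $J_{\sigma,z'}$. Let $\calE_\sigma$ be the groupoid whose objects are the vertices of $\sigma$ and whose morphisms $z\to z'$ are the elements of $B$ that agree with $y_{z'}y_z^{-1}$ on a neighborhood of $J_{\sigma,z}$. Let $D_\sigma$ be the chain complex of its nerve.

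By Lemma~\ref{lem:extension} the groupoid $\calE_\sigma$ is connected. If $J_{\sigma,z}=[a,b]$, then its vertex group at $z$ is $B((0,a))\times B((b,1))$. For a face $\sigma'\subset\sigma$ we have $J_{\sigma',z}\supseteq J_{\sigma,z}$, so $D_{\sigma'}\subseteq D_\sigma$. By Lemma~\ref{lem:stable} and the K\"unneth formula, this inclusion is an isomorphism in homology, and $H_q(D_\sigma)$ is finite-dimensional for $q<d$.

There is a chain map $\psi_\sigma\colon D_\sigma\to C_*(\Rips_G(G)/L_x)$ given by
\[
\bigl(z_0\xrightarrow{s_1}z_1\to\cdots\xrightarrow{s_j}z_j\bigr)\ \longmapsto\ (g,\ s_1g,\ \dots,\ s_j\cdots s_1g)L_x ,
\]
where $g\in G$ is any element with $g_x=y_{z_0}$. These maps are compatible with the inclusions. The germs at $x$ of the entries on the right are $y_{z_0},\dots,y_{z_j}$.

Next we restrict to finitely many elements of $G$. Order the vertices of $Z$, and define the \emph{type} of a simplex $\sigma=\{z_0<\dots<z_p\}$ to be the tuple $(y_{z_i}y_{z_0}^{-1})_i$. There are finitely many types. If we name objects by their positions, then $\calE_\sigma$ and its subgroupoids $\calE_{\sigma'}$ depend only on the type of $\sigma$.

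By induction on $\dim\sigma$, choose finite-dimensional subcomplexes $D'_\sigma\subseteq D_\sigma$, depending only on the type, such that $D'_\sigma$ contains $D'_{\sigma'}$ for all faces $\sigma'$ and
\[
H_q(D'_\sigma)\to H_q(D_\sigma)\text{ is an isomorphism for }q<d.
\]
To do this, start with the sum of the $D'_{\sigma'}$. For $q=0,\dots,d-1$ in turn, add finitely many $q$-cycles to make the map on $H_q$ surjective, and then finitely many $(q+1)$-chains to make it injective. Altogether only finitely many elements of $G$ occur as labels. So there is a finite $X\subseteq G$ such that $\psi_\sigma(D'_\sigma)\subseteq C_*(\Rips_X(G)/L_x)$ for every $\sigma$.

Now let $\mathbb D$ be the homotopy colimit of the $D'_\sigma$ over the face poset of $Z$. This is the total complex of the double complex
\[
\mathbb D_{p,q}=\bigoplus_{\sigma_0\subsetneq\dots\subsetneq\sigma_p}(D'_{\sigma_0})_q .
\]
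The maps $\psi_\sigma$ on the column $p=0$, extended by zero, form a chain map $\psi\colon\mathbb D\to C_*(\Rips_X(G)/L_x)$. For $q<d$ the spaces $H_q(D'_\sigma)$ form a local system $\mathcal H_q$ of finite rank on $Z$, with $\mathcal H_0=k$. The spectral sequence of $\mathbb D$ has $E^2_{p,q}=H_p(Z;\mathcal H_q)$ in this range.

Let $W$ be the image of the edge map $e\colon H_d(\mathbb D)\to E^2_{d,0}=H_d(Z)$. It is the common kernel of the successive differentials into the positions $(d-i,i-1)$, $2\le i\le d$. For $d=1$ there are no such differentials. For $d\ge2$ the complex $Z$ is simply connected, so the local systems are constant. Then $E^2_{d-i,i-1}$ vanishes for $i<d$ and is finite-dimensional for $i=d$. Hence $W$ has finite codimension.

Finally, forgetting the labels $s_i$ maps $D'_\sigma$ to the chain complex of all tuples of vertices of $\sigma$, which has the homology of a point. The homotopy colimit of these complexes maps quasi-isomorphically to the ordered chain complex of $Z$, and the resulting map $H_d(\mathbb D)\to H_d(Z)$ is $e$. Therefore $\rho_*\psi_*$ equals $e$ followed by the map induced by $z\mapsto y_z$.
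\end{proof}

\section{Disproving type $\FP_m$}\label{sec:negative}

The obstruction is the one that governs finiteness properties of metabelian groups.

\begin{definition}[Positive relation]
Let $m(P)$ be the least $m\ge1$ for which there are distinct $v_1,\dots,v_m\in\calS$ and real numbers $a_i>0$ such that $\sum_ia_iv_i$ vanishes on $P$. If there is no such $m$, put $m(P)=\infty$.
\end{definition}

Suppose that $m=m(P)$ is finite, and fix such a relation. Note that $m\ge2$, and put $d=m-1$. Up to scaling there is no other linear relation among the restrictions of $v_1,\dots,v_m$ to $P$, since subtracting a suitable multiple of it would give a shorter positive relation. So $v=(v_1,\dots,v_m)$ maps $P$ onto a cocompact lattice in the hyperplane $\{h\in\R^m\mid\sum_ia_ih_i=0\}$.

We use spheres in a product of trees, of the kind familiar from \cite{Abe86,Bux04}. Let $\calO_i$ be the valuation ring of $K_{v_i}$ and let $\pi_i$ be a uniformizer. The Bruhat--Tits tree $\tree_i$ has as vertices the balls $b+\pi_i^h\calO_i$, and its edges are the maximal proper inclusions. We call $h$ the \emph{height} of the ball. The group $\widehat M$ acts on $\tree_i$, and we put
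\[
\theta_i(\gamma)=\gamma^{-1}(\calO_i).
\]
If $\gamma'\gamma^{-1}$ ranges over a compact set, then the distance from $\theta_i(\gamma)$ to $\theta_i(\gamma')$ is bounded. The heights $h_i$ of the vertices $\theta_i(\gamma)$ always satisfy $\sum_ia_ih_i=0$.

For $n\ge1$ let $\ell_{n,i}\colon\R\to\tree_i$ be the geodesic line with
\[
\ell_{n,i}(j)=\pi_i^{j-n}\calO_i\quad\text{and}\quad\ell_{n,i}(-j)=\pi_i^{-n}+\pi_i^{j-n}\calO_i\qquad(j=0,1,2,\dots).
\]
Let $f_{n,i}\colon\tree_i\to\R$ be the nearest point projection to this line, expressed in its parameter. Define $f_n\colon M\to\R^m$ by $f_n(y)=(f_{n,i}\theta_i(y))_i$, and put $\xi=(\frac12,\dots,\frac12)$.

\begin{lemma}\label{lem:degree}
Let $\Sigma\subseteq M$ be finite. For all large $n$, the affine extension of $f_n$ to the realization of $\Rips_\Sigma(M)$ misses $\xi$. It therefore induces a linear map
\[
\deg_n\colon H_d(\Rips_\Sigma(M))\to H_d(\R^m\setminus\{\xi\})\cong k.
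\]
\end{lemma}

\begin{proof}
There is a constant $c$ such that the vertices of any simplex have $\theta_i$-images at distance at most $c$ from each other, for every $i$. Suppose that the image of a simplex contains $\xi$. For each $i$, the function $f_{n,i}\theta_i$ is then at most $0$ on one of its vertices and at least $1$ on another. The geodesic between the two images in $\tree_i$ passes through $\ell_{n,i}(0)$, which has height $-n$. So for any vertex $y$ of the simplex, all the $\theta_i(y)$ have height at most $2c-n$. For $n>2c$ this contradicts $\sum_ia_ih_i=0$.
\end{proof}

\begin{proposition}\label{prop:spheres}
There are $Z$, $(y_z)$ and $\Sigma_0$ as in Proposition~\ref{prop:lift} such that $H_d(Z)\to H_d(\Rips_\Sigma(M))$ has infinite-dimensional image for every finite $\Sigma\supseteq\Sigma_0$.
\end{proposition}

\begin{proof}
In this proof, bounds are independent of $n$. Consider the $d$-sphere
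\[
Z_n=\Bigl\{s\in\R^m\Bigm|\sum_ia_i|s_i|=n\sum_ia_i\Bigr\}.
\]
Triangulate it by affine simplices of diameter at most $1$, with $(n,\dots,n)$ as a vertex.

Choose a subgroup $P_1\le P$ that $v$ maps isomorphically onto $v(P)$. For a vertex $s$, the vector $(|s_i|-n)_i$ lies in the hyperplane spanned by $v(P)$. Choose $p(s)\in P_1$ such that $v(p(s))$ is at bounded distance from this vector. Let $\beta(s)\in\Ad$ have $v_i$-component $\pi_i^{-n}$ whenever $s_i<0$, and let all its other components be $0$. Define $\gamma(s)\in\widehat M$ by
\[
\gamma(s)^{-1}(t)=p(s)t+\beta(s).
\]
By Lemma~\ref{lem:window}(1) there is $y_s\in M\cap\Omega\gamma(s)$ with $y_s(x)\in O$. Then $\theta_i(y_s)$ is at bounded distance from $\ell_{n,i}(s_i)$. At the vertex $(n,\dots,n)$ we take $p(s)=1$, so that $\gamma(s)=1$, and we use the same $y_s$ for all $n$.

Let $s$ and $s'$ be adjacent. The slope $p(s)/p(s')$ of $\gamma(s')\gamma(s)^{-1}$ lies in a fixed finite set. The translation part is $p(s')^{-1}(\beta(s)-\beta(s'))$. Its only possible non-zero components are at those $v_i$ for which exactly one of $s_i$ and $s'_i$ is negative. In that case $|s'_i|\le1$, so $v_i(p(s'))+n$ is bounded, and the component is bounded. Hence $y_{s'}y_s^{-1}$ lies in a fixed compact subset of $\widehat M$. By Lemma~\ref{lem:window}(2) it lies in a fixed finite set $\Sigma_0$.

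Let $Z$ be the wedge of all the $Z_n$ at the vertices $(n,\dots,n)$, and let $w_n\in H_d(\Rips_\Sigma(M))$ be the image of the fundamental class of $Z_n$. The map $s\mapsto f_n(y_s)$, extended affinely, is at bounded distance from the inclusion $Z_n\subset\R^m$. So $\deg_n(w_n)\ne0$ for large $n$.

If $n'<n$, then every ball on the line $\ell_{n',i}$ is contained in $\pi_i^{-n'}\calO_i$, so $f_{n,i}\ge n-n'$ on that line. If $n-n'$ is large enough, the image of $Z_{n'}$ under $f_n$ therefore lies in the convex set $[1,\infty)^m$, and $\deg_n(w_{n'})=0$. It follows that the $w_n$ along a sufficiently sparse sequence are linearly independent.
\end{proof}

\begin{theorem}\label{thm:negative}
If $m=m(P)$ is finite, then $F_P$ is not of type $\FP_m$ over any field.
\end{theorem}

\begin{proof}
Suppose that $G$ is of type $\FP_m$ over $k$. By Lemma~\ref{lem:fg_homology}, $H_q(B)$ is finite-dimensional for $q\le m$. The group $L_x$ has the normal subgroup $B((0,x))\times B((x,1))$, and the quotient embeds in $P\times P$. So $H_d(L_x)$ is finite-dimensional, by Lemma~\ref{lem:stable} and the spectral sequence of this extension.

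Apply Proposition~\ref{prop:lift} to the data from Proposition~\ref{prop:spheres} to obtain $X$ and $W$. Take $X'$ from Lemma~\ref{lem:finite_image} with $L=L_x$. Let $\Sigma$ be a finite set containing $\Sigma_0$ and all affine pieces of elements of $X'$. By Observation~\ref{obs:germ}, the map
\[
\rho_*\colon H_d(\Rips_X(G)/L_x)\to H_d(\Rips_\Sigma(M))
\]
factors through $H_d(\Rips_{X'}(G)/L_x)$, so its image is finite-dimensional. But this image contains the image of $W$. That is infinite-dimensional by Proposition~\ref{prop:spheres}, because $W$ has finite codimension in $H_d(Z)$.
\end{proof}

\begin{remark}
By \AA berg's theorem \cite{Abe86}, $A\rtimes P$ is of type $\FP_m$ exactly when $m<m(P)$. So Theorem~\ref{thm:negative} says that type $\FP_m$ passes from $F_P$ to $A\rtimes P$, as it would to a retract.
\end{remark}

\section{Proof of the Main Theorem and examples}\label{sec:proof}

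Here is the general form of the result.

\begin{theorem}\label{thm:precise}
Let $P$ be a finitely generated group of positive real algebraic numbers, of rank $r\ge1$.
\begin{enumerate}
\item The group $F_P$ is finitely generated if and only if $H_2(A_0\rtimes P;\Z)$ is.
\item If $P$ has no basis of algebraic integers, then $m(P)\le r+1$, and $F_P$ is not of type $\FP_{m(P)}$ over any field.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Theorem~\ref{thm:fg}. For (2), suppose that $m(P)=\infty$. If $\calS$ is empty, then $P$ consists of units. Otherwise, by Gordan's theorem, the open cone in $P\otimes\R$ on which all $v\in\calS$ are positive is non-empty. So it contains a primitive element $u\in P$. Extend $u$ to a basis of $P$, and multiply the other basis elements by a large power of $u$. The result is a basis of algebraic integers.

Under the hypothesis of (2), $m(P)$ is therefore finite. The valuations in a shortest positive relation span a subspace of dimension $m(P)-1$ in $\operatorname{Hom}(P,\R)$, so $m(P)\le r+1$. Now apply Theorem~\ref{thm:negative}.
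\end{proof}

\begin{proof}[Proof of the Main Theorem]
Since $A_0\le\Q$ is locally cyclic, $H_2(A_0)=0$. The group $H_1(P;A_0)$ is a finitely generated $A$-module annihilated by $A_0$, so it is finite. The group $H_2(P)$ is finitely generated. By the spectral sequence of $A_0\rtimes P$, the group $H_2(M)$ is finitely generated, and hence so is $F_P$.

If $P$ is not generated by integers, then $F_P$ is not of type $\FP_{r+1}$ by Theorem~\ref{thm:precise}(2). If $P$ is generated by integers, then every $v\in\calS$ is positive on the product of these generators. So $m(P)=\infty$, and by the previous proof $P$ has a basis of integers. For such $P$, Stein \cite{Ste92} proved that $F_P$ is finitely presented and of type $\FP_\infty$.
\end{proof}

The Corollary in the introduction is the case $r=1$. For arbitrary cyclic slope groups we obtain:

\begin{corollary}\label{cor:cyclic}
Let $\lambda>1$ be a real number.
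\begin{enumerate}
\item The group $F_\lambda$ is finitely generated if and only if $\lambda$ is algebraic and is either a unit or not Galois conjugate to $\lambda^{-1}$.
\item If $F_\lambda$ is of type $\FP_2$, then $\lambda$ or $\lambda^{-1}$ is an algebraic integer.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\lambda$ is transcendental then $\Z[\lambda^{\pm1}]/(\lambda-1)\cong\Z$. So $F_\lambda$ is not finitely generated, by the necessary condition of Bieri and Strebel recalled in the introduction. Assume that $\lambda$ is algebraic. Then (2) follows from Theorem~\ref{thm:precise}(2).

For (1), note that $\lambda-1$ is injective on $A_0$. By the Wang sequence, $H_2(M)$ is the cokernel of $\lambda\wedge\lambda-1$ on the torsion-free group $\bigwedge^2A_0$, which has finite rank. The eigenvalues of $\lambda\wedge\lambda$ are the products of two distinct conjugates of $\lambda$. If $\lambda$ is not conjugate to $\lambda^{-1}$, then none of them is $1$. The cokernel is then annihilated by a non-zero integer, and so it is finite. If $\lambda$ is a unit, then $A_0$ is a finitely generated abelian group, and so is the cokernel.

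In the remaining case $\lambda$ is not an algebraic integer, so $A_0\cong A$ is not finitely generated as a group. The field $K$ has an involution $a\mapsto\bar a$ with $\bar\lambda=\lambda^{-1}$. The form
\[
\omega(a,b)=\operatorname{Tr}_{K/\Q}\bigl((\lambda-\lambda^{-1})\,a\bar b\bigr)
\]
is alternating, non-degenerate and invariant under multiplication by $\lambda$. It induces a homomorphism $H_2(M)\to\Q$. If the image were finitely generated, then pairing with a $\Q$-basis of $K$ contained in $A_0$ would embed $A_0$ in a finitely generated abelian group. So $H_2(M)$ is not finitely generated. In all three cases Theorem~\ref{thm:fg} gives the claim.
\end{proof}

\begin{example}[Slopes $3/2$]
For $P=\langle3/2\rangle$ we have $A=\Z[1/6]$, and $v_2+v_3$ vanishes on $P$. So $F_{3/2}$ is finitely generated, as shown in \cite{BF24}, but it is not of type $\FP_2$ over any field. In contrast, the group $F_{\langle2,3\rangle}$ has the same breakpoints and is of type $\F_\infty$.
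\end{example}

\begin{example}[Not finitely generated]\label{ex:notfg}
Let $\lambda=(7+\sqrt{33})/4$, a root of $2t^2-7t+2$. It is conjugate to $\lambda^{-1}$ and is not a unit, so $F_\lambda$ is not finitely generated. Yet $P$ is cyclic, $A$ is a cyclic $\Z[P]$-module, and $A/A_0\cong\Z/3\Z$. Thus all the necessary conditions of Bieri and Strebel hold.
\end{example}

\begin{example}[Higher rank]
Let $p_1,\dots,p_m$ be distinct primes, where $m\ge2$, and let $P$ be generated by the quotients $p_i/p_1$. Then $m(P)=m$. So $F_P$ is finitely generated and is not of type $\FP_m$. For $m\ge3$ we do not know whether it is of type $\F_{m-1}$.
\end{example}

\begin{thebibliography}{SWZ19}

\bibitem[\AA be86]{Abe86} H.~\AA berg, \emph{Bieri--Strebel valuations (of finite rank)}, Proc. London Math. Soc. (3) \textbf{52} (1986), 269--304.

\bibitem[Alo94]{Alo94} J.~M. Alonso, \emph{Finiteness conditions on groups and quasi-isometries}, J. Pure Appl. Algebra \textbf{95} (1994), 121--129.

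\bibitem[BF24]{BF24} J.~Burillo and M.~Felipe, \emph{Finite generation for the group $F(3/2)$}, preprint, 2024.

\bibitem[Bro87]{Bro87} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987), 45--75.

\bibitem[BS16]{BS16} R.~Bieri and R.~Strebel, \emph{On groups of PL-homeomorphisms of the real line}, Math. Surveys Monogr. 215, Amer. Math. Soc., 2016.

\bibitem[Bux04]{Bux04} K.-U. Bux, \emph{Finiteness properties of soluble arithmetic groups over global function fields}, Geom. Topol. \textbf{8} (2004), 611--644.

\bibitem[BZ22]{BZ22} J.~Belk and M.~C.~B. Zaremsky, \emph{Twisted Brin--Thompson groups}, Geom. Topol. \textbf{26} (2022), 1189--1223.

\bibitem[Cle00]{Cle00} S.~Cleary, \emph{Regular subdivision in $\Z[\frac{1+\sqrt5}{2}]$}, Illinois J. Math. \textbf{44} (2000), 453--464.

\bibitem[Gol23]{Gol23} G.~Golan Polak, \emph{The generation problem in Thompson group $F$}, Mem. Amer. Math. Soc. \textbf{292} (2023).

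\bibitem[Gre87]{Gre87} P.~Greenberg, \emph{Pseudogroups from group actions}, Amer. J. Math. \textbf{109} (1987), 893--906.

\bibitem[GS87]{GS87} \'E.~Ghys and V.~Sergiescu, \emph{Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. \textbf{62} (1987), 185--239.

\bibitem[HSZ26]{HSZ26} J.~Hyde, R.~Skipper and M.~C.~B. Zaremsky, \emph{Action graphs, semiconjugacy, and non-embedding in Thompson's group $V$}, arXiv:2605.20564.

\bibitem[LSW25]{LSW25} C.~Llosa Isenrich, E.~Schesler and X.~Wu, \emph{Infinitely presented simple groups separated by homological finiteness properties}, arXiv:2510.01952.

\bibitem[Nek19]{Nek19} V.~Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 707--732.

\bibitem[Ste92]{Ste92} M.~Stein, \emph{Groups of piecewise linear homeomorphisms}, Trans. Amer. Math. Soc. \textbf{332} (1992), 477--514.

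\bibitem[SWZ19]{SWZ19} R.~Skipper, S.~Witzel and M.~C.~B. Zaremsky, \emph{Simple groups separated by finiteness properties}, Invent. Math. \textbf{215} (2019), 713--740.

\bibitem[Tan23]{Tan23} O.~Tanner, \emph{Studying Stein's groups as topological full groups}, preprint, 2023.

\bibitem[Win22]{Win22} N.~Winstone, \emph{Irrational-slope versions of Thompson's groups}, PhD thesis, Royal Holloway, University of London, 2022.

\end{thebibliography}

\end{document}
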